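\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathsf P}
\newcommand{\cC}{\mathsf C}
\newcommand{\cV}{\mathsf V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

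\begin{document}

\title[Debye Screening for the Planar Coulomb Gas]
{Debye Screening and Uniqueness of the Bulk Phase for the Planar Coulomb Gas
down to the Ginibre Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Debye screening for the two-dimensional one-component plasma at every
coupling \(0<\Gamma\le2\), where \(\Gamma=2\) is the Ginibre ensemble.  In a
neutral system, covariances of observables decay exponentially with the
distance measured in Debye lengths.  The constants are explicit and do not
depend on the particle number or the temperature.  For the Gibbs measure of the
modulated energy, the result covers all inverse temperatures up to
\(4\pi(N-1)\).  We give three applications.  The first is a Poincar\'e
inequality with optimal constant for symmetric observables.  The second is the
existence of the bulk scaling limit.  It is the same for all smooth backgrounds
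and for the quadratic confining potential, it is invariant under isometries and
exponentially mixing, and its number variance in a disk is bounded by the
perimeter.  The third is that this process is the only minimizer of the
Lebl\'e--Serfaty free energy, which identifies the limit of the empirical field
for general confining potentials.  The proof uses the \(\db\)-complex on the
\(N\)-particle space, with an exponential weight attached to each particle.
\end{abstract}

\maketitle

\section{Introduction}

A charge placed in a plasma is expected to be neutralized within a few Debye
lengths, so that distant regions are nearly independent in spite of the long
range of the force.  For the planar Coulomb gas this can be checked by
computation at one temperature, where the gas is determinantal.  The purpose of
this article is to prove it at that temperature and at all higher ones, and to
deduce that the gas has a single bulk phase there.

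Identify \(\mathbb R^2\) with \(\C\) and let \(g(z)=-\frac1{2\pi}\log|z|\).
The modulated energy of \(z_1,\dots,z_N\) relative to a probability density
\(\rho\) is
\[
 \mathcal U_{N,\rho}
 =\frac1{N-1}\sum_{i<j}g(z_i-z_j)-\sum_{i}(g*\rho)(z_i)
  +\frac N2\int(g*\rho)\rho ,
\]
and its Gibbs measure at inverse temperature \(\beta>0\) is
\[
 \dd\cP^\beta_{N,\rho}
 =\cZ_{N,\rho}(\beta)^{-1}e^{-\beta\mathcal U_{N,\rho}}\dd\rho^{\otimes N}.
\]
For bounded and rapidly decaying \(\rho\), Wang and Zhao \cite{WZ} proved that
\(\log\cZ_{N,\rho}(\beta)\le C\beta\log(2+\beta)\) uniformly in \(N\), and they
computed the limit at fixed \(\beta\); see also \cite{DGR}.  At fixed \(\beta\)
the Gibbs measure therefore stays at bounded entropy from a product measure.
The regime of statistical mechanics is \(\beta\) of order \(N\).  There the
entropy bound is of order \(N\log N\), the Debye length is comparable to the
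distance between particles, and a bound on the partition function says little
about correlations.

It is convenient to consider all measures of the form
\begin{equation}\label{eq:gas}
 \dd\cP_{N,Q}
 =\frac1{\cZ}\prod_{i<j}|z_i-z_j|^\Gamma\prod_{i=1}^Ne^{-Q(z_i)}\dd z_i .
\end{equation}
The measure \(\cP^\beta_{N,\rho}\) corresponds to
\begin{equation}\label{eq:dictionary}
 \beta=2\pi\Gamma(N-1),\qquad Q=Q_\rho:=-\log\rho-\beta\,g*\rho .
\end{equation}
Throughout, \(\beta\) and \(\Gamma\) are related by \eqref{eq:dictionary}.  The
other basic example is the \emph{quadratic gas},
\(Q(z)=\frac{\beta}{4\pi}|z|^2\).  Its particles fill the unit disk, and for
\(\Gamma=2\) it is the Ginibre ensemble.

\begin{assumption}\label{ass}
We have \(N\ge2\) and \(0<\Gamma\le2\).  The potential \(Q\) is smooth and
real, \(\Delta Q\) is bounded and strictly positive, and \(\cZ<\infty\).
\end{assumption}

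We call \(Q\) \emph{neutral} if \(Q(z)-(\Gamma(N-1)+4)\log|z|\) is bounded near
infinity.  Let \(\rho_*(z)=\pi^{-1}(1+|z|^2)^{-2}\).  A \emph{background} is a
probability density \(\rho\) such that \(\log(\rho/\rho_*)\) extends smoothly
to the Riemann sphere.  For a background, \(Q_\rho\) is neutral and
\begin{equation}\label{eq:curvature}
 \Delta Q_\rho=(\beta+2K_\rho)\rho,\qquad
 K_\rho:=-\frac{\Delta\log\rho}{2\rho}.
\end{equation}
The bounded function \(K_\rho\) is the Gauss curvature of the metric
\(\rho|\mathrm dz|^2\), whose distance we denote by \(\dist_\rho\).  Thus
\(\cP^\beta_{N,\rho}\) is a neutral plasma on a sphere with an arbitrary smooth
metric.

\subsection{Screening at the Debye rate}

An \emph{observable} is a symmetric, locally Lipschitz, square-integrable
function of \(z_1,\dots,z_N\).  It is \emph{localized in} \(A\subset\C\) if
\(\nabla_iF=0\) almost everywhere on \(\{z_i\notin A\}\).  Write
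\[
 \cE_\rho(F)=\E\sum_{i=1}^N\frac{|\nabla_iF|^2}{\rho(z_i)} .
\]

\begin{theorem}\label{thm:screening}
Let \(\rho\) be a background, let \(0<\beta\le4\pi(N-1)\), and suppose that
\(\lambda:=\beta+2\inf K_\rho>0\).  Let \(F\) and \(G\) be real observables
localized in \(A\) and \(B\), with \(\cE_\rho(F)\) and \(\cE_\rho(G)\) finite,
and put \(D=\sqrt\lambda\,\dist_\rho(A,B)\).  Then, under
\(\cP^\beta_{N,\rho}\),
\begin{equation}\label{eq:screening}
 |\Cov(F,G)|\le\frac e\lambda\,(1+D)\,e^{-D}\,
 \cE_\rho(F)^{1/2}\,\cE_\rho(G)^{1/2}.
\end{equation}
\end{theorem}

The local Debye length is \((\beta\rho)^{-1/2}\).  Up to the curvature
correction, \(D\) is therefore the number of Debye lengths between \(A\) and
\(B\), and the exponent in \eqref{eq:screening} is the one predicted by
Debye--H\"uckel theory.  No smallness of the coupling is required beyond
\(\Gamma\le2\).

Theorem~\ref{thm:screening} is a special case of a weighted inequality, from
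which all our other results are derived.  For a function \(\omega\) on \(\C\)
and a complex observable \(F\), set
\begin{equation}\label{eq:D}
 \cD_\omega(F)^2
 =\E\sum_{i=1}^Ne^{2\omega(z_i)}\frac{4|\db_iF|^2}{\Delta Q(z_i)},
 \qquad \db_i=\frac{\partial}{\partial\bar z_i}.
\end{equation}
If \(F\) is real, then \(4|\db_iF|^2=|\nabla_iF|^2\).  We call \(F\)
\emph{rotation invariant} if it is unchanged when all the \(z_i\) are
multiplied by the same \(e^{\mathrm i\vartheta}\).

\begin{theorem}\label{thm:weighted}
Under Assumption~\ref{ass}, let \(F,G\) be complex observables with
\(\cD_0(F)\) and \(\cD_0(G)\) finite.  Suppose that either \(Q\) is neutral, or
\(Q\) is radial and \(G\) is rotation invariant.  Let
\(\omega:\C\to\mathbb R\) be Lipschitz and constant outside a compact set, with
\(|\nabla\omega|^2\le\theta^2\Delta Q\) for some \(0\le\theta<1\).  Then, under
\(\cP_{N,Q}\),
\begin{equation}\label{eq:weighted}
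 |\Cov(F,G)|\le\frac1{1-\theta^2}\,\cD_\omega(F)\,\cD_{-\omega}(G).
\end{equation}
\end{theorem}

The usual approach to covariances, due to Helffer and Sj\"ostrand \cite{HS},
involves the Hessian of the energy.  For the Coulomb gas this matrix has no
sign, and its entries decay only like \(|z_i-z_j|^{-2}\).  We use the complex
Hessian instead.  Since \(\log|z_i-z_j|\) is pluriharmonic off the diagonal,
the complex Hessian has no long-range part at all.  Its contribution on the
diagonal has the wrong sign, but this can be repaired when \(\Gamma\le2\).
Write the interaction as \(|\cV|^2\,|\cV|^{\Gamma-2}\), where \(\cV\) is the
Vandermonde determinant.  The first factor is absorbed into the observable, and
the second is a plurisubharmonic weight.

The covariance is then expressed through a \((0,1)\)-form with one component
for each particle.  The main step is to multiply the \(i\)th component by
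\(e^{2\omega(z_i)}\).  This costs only \(|\db\omega(z_i)|^2\), whatever the
positions of the other particles, and the cost is paid by the background charge
\(\Delta Q(z_i)\).

\begin{remark}
The method is two-dimensional, and it stops at \(\Gamma=2\).  We prove nothing
for \(\Gamma>2\), although screening is expected to persist there.  For a
confining potential that is not radial, the holomorphic modes carried by the
edge of the gas are an obstruction.  For such potentials we obtain the limit of
spatially averaged local statistics (Theorem~\ref{thm:unique}), but not the
limit at a given point.
\end{remark}

\subsection{Three applications}

\subsubsection{Application I: Optimal Poincar\'e inequalities}

\begin{theorem}\label{thm:gap}
Let \(0<\beta\le4\pi(N-1)\) and let \(F\) be a real observable.
\begin{enumerate}
\item[(i)] With \(\rho\) and \(\lambda\) as in Theorem~\ref{thm:screening},
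\(\lambda\Var(F)\le\cE_\rho(F)\) under \(\cP^\beta_{N,\rho}\).  For
\(\rho=\rho_*\), the constant \(\lambda=\beta+8\pi\) is optimal for every
\(N\).
\item[(ii)] For the quadratic gas,
\(\frac\beta{2\pi}\Var(F)\le\E\sum_i|\nabla_iF|^2\).  The constant is optimal
for every \(N\).
\end{enumerate}
\end{theorem}

Part (ii) says that the Langevin dynamics with generator
\(\beta^{-1}(\Delta+\nabla\log\cP_{N,Q}\cdot\nabla)\) has spectral gap exactly
\(1/(2\pi)\) on symmetric functions, for all \(N\) and all
\(\beta\le4\pi(N-1)\).

\subsubsection{Application II: The bulk limit and its universality}

A \emph{local observable} is a real function \(F\) of locally finite point
configurations with the following two properties.  It depends only on the
points in a bounded open set \(A_F\).  It changes by at most \(L_F|y-y'|\) when
one point is moved from \(y\) to \(y'\).  Examples are \(\sum_y\varphi(y)\)
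and \(\exp(-\sum_y\varphi(y))\) with \(0\le\varphi\in C_c^\infty\).

\begin{theorem}\label{thm:limit}
For every \(0<\Gamma\le2\) there is a point process \(\cC_\Gamma\) on \(\C\),
of intensity one and invariant under all isometries, with the following
properties.
\begin{enumerate}
\item[(i)] Let \(\rho\) be a background, \(x_0\in\C\), and
\(y_i=\sqrt{(N-1)\rho(x_0)}\,(z_i-x_0)\).  For every local observable \(F\) and
all large \(N\),
\begin{equation}\label{eq:universality}
 \bigl|\E_{\cP^\beta_{N,\rho}}F(\{y_1,\dots,y_N\})-\E_{\cC_\Gamma}F\bigr|
 \le CN^{-1/2},
\end{equation}
locally uniformly in \(x_0\).
\item[(ii)] The same holds for the quadratic gas and \(|x_0|<1\), with
\(\rho(x_0)\) replaced by \(1/\pi\).
\item[(iii)] For local observables \(F,G\) and
\(D=\sqrt{2\pi\Gamma}\,\dist(A_F,A_G)\),
\[
 |\Cov_{\cC_\Gamma}(F,G)|
 \le\frac{e}{2\pi\Gamma}\,(1+D)\,e^{-D}\,L_FL_G\,|A_F|^{1/2}|A_G|^{1/2}.
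\]
\item[(iv)] For \(R\ge1\), the number of points of \(\cC_\Gamma\) in a disk of
radius \(R\) has variance at most \(C_\Gamma R\).
\end{enumerate}
\end{theorem}

We also show in Proposition~\ref{prop:quadratic} that the bulk of the quadratic
gas agrees with a neutral plasma up to an error \(e^{-c\sqrt N}\).  Hence
Theorem~\ref{thm:screening} applies to the quadratic gas at finite \(N\), up to
that error.

\subsubsection{Application III: Uniqueness of the free energy minimizer}

Lebl\'e and Serfaty \cite{LS} introduced a free energy \(\cF_\Gamma^m\) for
stationary point processes in a background of density \(m\).  They proved that
it governs the microscopic behavior of the gas with potential
\(Q=\Gamma NV/2\).  Its minimizers are the possible phases of the gas.  We
recall their result in Section~\ref{sec:unique}.  Let \(\cC_\Gamma^m\) be the
dilation of \(\cC_\Gamma\) with intensity \(m\).

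\begin{theorem}\label{thm:unique}
For \(0<\Gamma\le2\) and \(m>0\), the only minimizer of \(\cF_\Gamma^m\) is
\(\cC_\Gamma^m\).  Consequently, let \(V\) be any potential covered by
\cite{LS}, with equilibrium density \(\mu_V\) supported on \(\Sigma\).  Then
the tagged empirical field \eqref{eq:emp} converges in probability to
\[
 \frac1{|\Sigma|}\int_\Sigma\delta_x\otimes\cC_\Gamma^{\mu_V(x)}\dd x .
\]
\end{theorem}

In particular, the gas does not crystallize and has no coexistence of phases
for \(\Gamma\le2\).

\subsection{Related works}

At \(\Gamma=2\) the correlation functions are explicit \cite{Jancovici}.  The
physical theory of screening is reviewed in \cite{Martin}, and the perimeter
law for charge fluctuations was derived in \cite{MY} from assumptions on the
decay of correlations.  Exponential screening was proved by cluster expansions
at weak coupling for three-dimensional Coulomb systems \cite{BF,Imbrie} and for
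planar systems with charges of both signs \cite{Yang}.

For the planar one-component plasma at arbitrary temperature, the known results
include central limit theorems for smooth linear statistics \cite{LS2,BBNY},
local laws and subsequential bulk limits \cite{AS}, and hyperuniformity
\cite{Leble}; see \cite{Serfaty} for an account.  To our knowledge, exponential
decay of correlations was not known for this model at any fixed
\(\Gamma\ne2\), and neither were the conclusions of Theorems~\ref{thm:limit}
and~\ref{thm:unique} on the range \(0<\Gamma<2\).  In dimension one, the
minimizer of the free energy of the log gas is unique \cite{EHL}, and the
Helffer--Sj\"ostrand method gives the decay of correlations for Riesz gases
\cite{Boursier}.

The closest work in method is that of Berman \cite{Berman}.  He used
plurisubharmonicity on the \(N\)-particle space, in the same range of
temperatures, to prove sharp deviation inequalities for linear statistics.  The
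factorization of the interaction described above should be credited to him.
The unweighted estimate behind Theorem~\ref{thm:gap} is H\"ormander's
\cite{Hormander}.  Exponential weights go back to Agmon \cite{Agmon}, and they
were applied to the \(\db\)-equation in \cite{Christ,Delin}.  Those works use
one scalar weight and give decay in the ambient space, which here would be
\(\C^N\).  Screening requires decay in \(\C\) uniformly in \(N\).  We obtain it
by using a different weight on each component.

The dependence on \(N\) of the spectral gap of the planar gas was raised in
\cite{BCF}.  Uniform functional inequalities at mean-field temperatures are
proved in \cite{BM,Rosenzweig,GLNW}.  At \(\Gamma=2\), an optimal Poincar\'e
inequality is due to Chafa\"\i\ \cite{Chafai}.  Theorem~\ref{thm:gap} is close
to \cite{Berman,Chafai}, and it concerns symmetric observables only.  Our main
contribution is the spatial decay and its consequences.

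\subsection{Outline of the article}

Section~\ref{sec:prelim} recalls the facts we need about the \(\db\)-complex.
Theorems~\ref{thm:screening} and~\ref{thm:weighted} are proved in
Section~\ref{sec:screening}.  Sections~\ref{sec:gap}, \ref{sec:limit}
and~\ref{sec:unique} contain the three applications, in the order in which they
were stated.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write \(B_r\) for the disk of radius \(r\) centered at the origin,
\(\Cov(F,G)=\E[F\bar G]-\E F\,\E\bar G\), and
\[
 \cV=\prod_{i<j}(z_i-z_j),\qquad
 \kappa=\partial\db Q=\tfrac14\Delta Q .
\]
Radial functions are identified with functions of \(r=|z|\).  The quantity
\eqref{eq:D} is invariant under the changes of variable \(z\mapsto az+b\),
applied to all particles.

Since \(\Delta\log(1+|z|^2)=4\pi\rho_*\), we have \(K_{\rho_*}=4\pi\) and, up
to a constant,
\begin{equation}\label{eq:round}
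 Q_{\rho_*}=q_N\log(1+|z|^2),\qquad q_N=\tfrac12\Gamma(N-1)+2 .
\end{equation}
Stereographic projection maps \(\cP^\beta_{N,\rho_*}\) to the law on
\((\mathbb S^2)^N\) with density proportional to
\(\prod_{i<j}|X_i-X_j|^\Gamma\).  This law is invariant under rotations of the
sphere, so each \(z_i\) has density \(\rho_*\).

If \(\rho\) and \(\rho'\) are backgrounds, then \(g*(\rho-\rho')\) is bounded.
It solves a Poisson equation with smooth data on the sphere minus a point, and
so it is smooth on the whole sphere.  This shows that \(Q_\rho\) is neutral.

\subsection{The weighted \texorpdfstring{\(\db\)}{d-bar}-complex}

Let \(\Phi\) be a smooth plurisubharmonic function on \(\C^N\).  In this
subsection and in Section~\ref{subsec:general}, norms and inner products are
those of \(L^2(e^{-\Phi})\).  Let \(T\) and \(T_1\) be the maximal realizations
of \(\db\) on functions and on \((0,1)\)-forms
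\(\alpha=\sum_i\alpha_i\,\mathrm d\bar z_i\).  Let \(\cB\) be the orthogonal
projection onto \(\ker T\), the space of entire functions in
\(L^2(e^{-\Phi})\).  On \(\mathcal W=\Dom T^*\cap\Dom T_1\) define
\[
 \mathfrak q(\alpha,\gamma)
 =\langle T^*\alpha,T^*\gamma\rangle+\langle T_1\alpha,T_1\gamma\rangle .
\]
We use two standard facts \cite[Sections~4.1 and~4.2]{Hormander}.  Smooth
compactly supported forms are dense in \(\mathcal W\) for the graph norm, and
for such forms
\begin{equation}\label{eq:basic}
 \mathfrak q(\alpha,\gamma)
 =\sum_{i,j}\langle\db_j\alpha_i,\db_j\gamma_i\rangle
 +\sum_{i,j}\langle(\partial_i\db_j\Phi)\,\alpha_i,\gamma_j\rangle .
\end{equation}
Both terms on the right are nonnegative Hermitian forms.  Hence
\eqref{eq:basic} extends to \(\mathcal W\) by density.

\begin{lemma}\label{lem:resolvent}
Let \(f_1,f_2\in\Dom T\).  For each \(\delta>0\) there is
\(\alpha^\delta\in\mathcal W\) such that
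\begin{equation}\label{eq:resolvent}
 \mathfrak q(\alpha^\delta,\gamma)+\delta\langle\alpha^\delta,\gamma\rangle
 =\langle Tf_1,\gamma\rangle,\qquad\gamma\in\mathcal W,
\end{equation}
and \(\langle\alpha^\delta,Tf_2\rangle\to\langle f_1-\cB f_1,f_2\rangle\) as
\(\delta\downarrow0\).
\end{lemma}

\begin{proof}
Take \(\alpha^\delta=T(T^*T+\delta)^{-1}f_1\).  Then \(T_1\alpha^\delta=0\),
and
\[
 T^*\alpha^\delta=f_1-\delta(T^*T+\delta)^{-1}f_1\in\Dom T .
\]
Applying \(T\) gives \(TT^*\alpha^\delta+\delta\alpha^\delta=Tf_1\), which
implies \eqref{eq:resolvent}.  By the spectral theorem,
\(\delta(T^*T+\delta)^{-1}f_1\to\cB f_1\).
\end{proof}

Suppose that
\(\sum_{i,j}\partial_i\db_j\Phi\,\xi_i\bar\xi_j\ge\sum_ik(z_i)|\xi_i|^2\) for a
positive function \(k\).  Choosing \(\gamma=\alpha^\delta\) and
\(f_1=f_2=f\) gives H\"ormander's inequality
\begin{equation}\label{eq:hormander}
 \|f-\cB f\|^2\le\sum_i\|k(z_i)^{-1/2}\db_if\|^2 .
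\end{equation}

\section{Screening estimates}\label{sec:screening}

We first prove a weighted inequality for smooth \(\Phi\).  We then approximate
the Coulomb gas by such weights.

\subsection{General weighted estimate}\label{subsec:general}

\begin{proposition}\label{prop:agmon}
Let \(\kappa\) be continuous, bounded and positive.  Let \(c\) be bounded, with
\(0\le c(w)\le\eta|w|^{-2}\mathbf1_{|w|\le1}\).  Suppose that
\begin{equation}\label{eq:hessian}
 \sum_{i,j}\partial_i\db_j\Phi\,\xi_i\bar\xi_j
 =\sum_i\kappa(z_i)|\xi_i|^2+\sum_{i<j}c(z_i-z_j)|\xi_i-\xi_j|^2 .
\end{equation}
Let \(\omega\) be real, Lipschitz and constant outside a compact set, with
\(|\db\omega|^2\le\theta^2\kappa\).  Write \(\omega_i=\omega(z_i)\) and
\(\kappa_i=\kappa(z_i)\).  There is \(C_0=C_0(N,\kappa,\omega)\) such that, if
\(\theta^2+C_0\eta<1\), then for all \(f_1,f_2\in\Dom T\),
\[
 |\langle f_1-\cB f_1,f_2\rangle|
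 \le\frac{\bigl(\sum_i\|e^{\omega_i}\kappa_i^{-1/2}\db_if_1\|^2\bigr)^{1/2}
 \bigl(\sum_i\|e^{-\omega_i}\kappa_i^{-1/2}\db_if_2\|^2\bigr)^{1/2}}
 {1-\theta^2-C_0\eta}.
\]
\end{proposition}

\begin{proof}
Let \(\alpha=\alpha^\delta\) be given by Lemma~\ref{lem:resolvent}, and set
\[
 a_i=e^{\omega_i}\alpha_i,\qquad\gamma_i=e^{2\omega_i}\alpha_i .
\]
Since \(\kappa\) and \(c\) are bounded, \eqref{eq:basic} shows that the squared
graph norm of \(\mathcal W\) is equivalent to
\(\|\alpha\|^2+\sum_{i,j}\|\db_j\alpha_i\|^2\).  Multiplying the components by
bounded Lipschitz functions is continuous for this norm and preserves compact
support.  Hence \(\gamma\in\mathcal W\), and we may use it in
\eqref{eq:resolvent}.  We estimate the real part of each term in
\eqref{eq:basic}.

The weight on the \(i\)th component depends only on \(z_i\).  For \(j\ne i\)
this gives \(\db_j\alpha_i\,\overline{\db_j\gamma_i}=|\db_ja_i|^2\ge0\).  For
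\(j=i\),
\begin{align*}
 \re\bigl(\db_i\alpha_i\,\overline{\db_i\gamma_i}\bigr)
 &=\re\bigl[(\db_ia_i-a_i\db_i\omega_i)\,
   \overline{(\db_ia_i+a_i\db_i\omega_i)}\bigr]\\
 &=|\db_ia_i|^2-|\db_i\omega_i|^2|a_i|^2
 \ge-\theta^2\kappa_i|a_i|^2 .
\end{align*}
The first sum in \eqref{eq:hessian} contributes \(\sum_i\kappa_i|a_i|^2\).  For
the second sum,
\begin{align*}
 \re\bigl[(\alpha_i-\alpha_j)\overline{(\gamma_i-\gamma_j)}\bigr]
 &=|a_i|^2+|a_j|^2-2\cosh(\omega_i-\omega_j)\re(a_i\bar a_j)\\
 &\ge-\bigl(\cosh(\omega_i-\omega_j)-1\bigr)\bigl(|a_i|^2+|a_j|^2\bigr).
\end{align*}
Because \(\omega\) is bounded and Lipschitz,
\(\cosh(\omega_i-\omega_j)-1\le C|z_i-z_j|^2\).  Suppose that \(\omega\) is
constant outside \(B_R\).  The product
\(c(z_i-z_j)(\cosh(\omega_i-\omega_j)-1)\) is then at most \(C\eta\), and it
vanishes unless both points lie in \(B_{R+1}\), where \(\kappa\) is bounded
below.  The second sum therefore contributes at least
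\(-C_0\eta\sum_i\kappa_i|a_i|^2\).

Finally, \(\delta\langle\alpha,\gamma\rangle\ge0\).  Thus \eqref{eq:resolvent}
yields
\[
 (1-\theta^2-C_0\eta)\sum_i\|\kappa_i^{1/2}a_i\|^2
 \le\re\sum_i\langle e^{\omega_i}\db_if_1,a_i\rangle .
\]
By the Cauchy--Schwarz inequality,
\[
 \Bigl(\sum_i\|\kappa_i^{1/2}a_i\|^2\Bigr)^{1/2}
 \le\frac{\bigl(\sum_i\|e^{\omega_i}\kappa_i^{-1/2}\db_if_1\|^2\bigr)^{1/2}}
 {1-\theta^2-C_0\eta},
\]
uniformly in \(\delta\).  It remains to write
\(\langle\alpha,Tf_2\rangle=\sum_i\langle a_i,e^{-\omega_i}\db_if_2\rangle\),
to apply the Cauchy--Schwarz inequality again, and to let
\(\delta\downarrow0\).
\end{proof}

\subsection{Factorization of the interaction}\label{subsec:factor}

Fix a smooth convex function \(\chi_0\) on \(\mathbb R\) which is constant on
\((-\infty,-2]\) and satisfies \(\chi_0(s)=s\) for \(s\ge-1\).  For \(M\ge1\)
let
\[
 u_M(w)=M\chi_0\bigl(M^{-1}\log|w|\bigr).
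\]
This function is smooth on \(\C\).  It satisfies \(u_M(w)\ge\log|w|\), with
equality for \(|w|\ge e^{-M}\).  Its Laplacian is spread over \(M\) scales:
\begin{equation}\label{eq:spread}
 0\le\Delta u_M(w)=\frac{\chi_0''(M^{-1}\log|w|)}{M|w|^2}
 \le\frac{C}{M|w|^2}\mathbf1_{|w|\le1}.
\end{equation}
Define
\[
 \Phi_M=\sum_iQ(z_i)+(2-\Gamma)\sum_{i<j}u_M(z_i-z_j),
 \qquad\dd\nu_M=|\cV|^2e^{-\Phi_M}\dd z .
\]
Then \(\Phi_M\) satisfies \eqref{eq:hessian} with
\(c=\frac14(2-\Gamma)\Delta u_M\) and \(\eta=C/M\).  The hypothesis
\(\Gamma\le2\) is used here, to ensure that \(c\ge0\).  The density of
\(\nu_M\) is bounded by that of \(\cZ\,\cP_{N,Q}\) and converges to it
pointwise as \(M\to\infty\).

Let \(\Pi\) be the orthogonal projection of \(L^2(\nu_M)\) onto the symmetric
entire functions, and let \(\cB\) be the projection associated with
\(\Phi_M\).

\begin{lemma}\label{lem:projection}
Let \(G\in L^2(\nu_M)\) be symmetric.  Then \(\cB(G\cV)=(\Pi G)\cV\).  If \(Q\)
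is neutral, or if \(Q\) is radial and \(G\) is rotation invariant, then
\(\Pi G\) is constant.
\end{lemma}

\begin{proof}
The weight \(\Phi_M\) is symmetric, so \(\cB\) commutes with permutations.
Hence \(\cB(G\cV)\) is entire and antisymmetric.  It vanishes on each
hyperplane \(z_i=z_j\), and so it equals \(h\cV\) with \(h\) entire and
symmetric.  The function \((G-h)\cV\) is orthogonal in \(L^2(e^{-\Phi_M})\) to
\(h'\cV\) for every entire \(h'\in L^2(\nu_M)\).  This says that \(h=\Pi G\).

Suppose that \(Q\) is neutral.  For fixed distinct \(z_2,\dots,z_N\), the
density of \(\nu_M\) is comparable to \(|z_1|^{-4}\) for large \(z_1\).  An
entire function that is square integrable against \(|z_1|^{-4}\) near infinity
is constant, as one sees from its power series.  Thus \(h\) does not depend on
\(z_1\), and by symmetry it is constant.

Suppose that \(Q\) is radial.  Then \(\Pi\) commutes with rotations, so \(h\)
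is rotation invariant if \(G\) is.  In that case \(h(z)=h(0)\), by the mean
value property of \(\zeta\mapsto h(\zeta z)\) on the unit circle.
\end{proof}

\subsection{Proof of the screening estimates}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let \(f_1=F\cV\) and \(f_2=G\cV\).  Since \(\cV\) is holomorphic,
\(\db_if_1=\cV\,\db_iF\) and \(\db_if_2=\cV\,\db_iG\).  Both functions belong
to \(\Dom T\), because \(\Delta Q\) is bounded.  By
Lemma~\ref{lem:projection}, \(\Pi G\) is constant, so it equals the mean of
\(G\) under the normalization of \(\nu_M\).  Therefore
\[
 \langle f_1-\cB f_1,f_2\rangle=\langle f_1,f_2-\cB f_2\rangle
 =\int F\,\overline{(G-\Pi G)}\dd\nu_M .
\]
We have \(|\db\omega|^2=\frac14|\nabla\omega|^2\le\theta^2\kappa\).  Apply
Proposition~\ref{prop:agmon} for large \(M\) and divide by the mass of
\(\nu_M\).  This gives \eqref{eq:weighted} for the normalization of \(\nu_M\),
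with \(1-\theta^2-C_0C/M\) in place of \(1-\theta^2\).  Now let
\(M\to\infty\) with \(N\) fixed.  All integrals converge by dominated
convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:screening}]
By \eqref{eq:curvature}, Assumption~\ref{ass} holds and
\(\Delta Q_\rho\ge\lambda\rho\).  Let
\[
 \theta=\frac D{1+D},\qquad
 \omega=\theta\min\bigl\{\sqrt\lambda\,\dist_\rho(\cdot,A),D\bigr\}.
\]
Then \(|\nabla\omega|^2\le\theta^2\Delta Q_\rho\), with \(\omega=0\) on \(A\)
and \(\omega=\theta D\) on \(B\).

The function \(\omega\) has a limit \(\omega_\infty\) at infinity.  Subtract
from \(\omega\) the truncation of \(\omega-\omega_\infty\) to
\([-\varepsilon,\varepsilon]\).  The result is constant near infinity, obeys
the same gradient bound, and is within \(\varepsilon\) of \(\omega\).  Applying
Theorem~\ref{thm:weighted} and letting \(\varepsilon\downarrow0\), we obtain
\[
 |\Cov(F,G)|\le\frac{e^{-\theta D}}{(1-\theta^2)\lambda}\,
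 \cE_\rho(F)^{1/2}\cE_\rho(G)^{1/2}.
\]
To conclude, note that \(1-\theta^2\ge(1+D)^{-1}\) and \(\theta D\ge D-1\).
\end{proof}

\section{Application I: Optimal Poincar\'e inequalities}\label{sec:gap}

For radial potentials we allow a perturbation of the measure, which will be
needed in Section~\ref{sec:unique}.

\begin{proposition}\label{prop:radial}
Under Assumption~\ref{ass}, let \(Q\) be radial.  Let \(W\) be real, smooth,
bounded, symmetric and rotation invariant.  Suppose that, for some
\(0\le\tau<1\),
\[
 \sum_{i,j}\partial_i\db_jW\,\xi_i\bar\xi_j\ge-\tau\sum_i\kappa(z_i)|\xi_i|^2 .
\]
Then, under the probability measure proportional to \(e^{-W}\cP_{N,Q}\), every
real observable satisfies
\[
 \Var(F)\le\frac2{1-\tau}\,\E\sum_i\frac{|\nabla_iF|^2}{\Delta Q(z_i)} .
\]
\end{proposition}

\begin{proof}
We may assume that the right-hand side is finite.  Replace \(\Phi_M\) by
\(\Phi_M+W\) in Section~\ref{subsec:factor}, and normalize \(\nu_M\).  Subtract
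a constant so that \(F\) has mean zero, and let \(h=\Pi F\).  The identity
\(\cB(F\cV)=h\cV\) holds as before.  Inequality \eqref{eq:hormander} with
\(k=(1-\tau)\kappa\) then gives
\[
 \E|F-h|^2\le\frac1{1-\tau}\,\E\sum_i\frac{|\nabla_iF|^2}{\Delta Q(z_i)} .
\]
Averaging over rotations shows that \(h(0)=\E h=\E F=0\) and
\(\E h^2=h(0)^2=0\).  Since \(F\) is real,
\[
 \E[(F-h)h]=\E[Fh]=\overline{\E[F\bar h]}=\E|h|^2 .
\]
Hence \(\E|h|^2\le\E|F-h|^2\), and
\(\E F^2=\E|F-h|^2+\E|h|^2\le2\,\E|F-h|^2\).  Let \(M\to\infty\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The inequality in (i) is Theorem~\ref{thm:weighted} with \(\omega=0\) and
\(G=F\).  To see that it is optimal for \(\rho_*\), let
\[
 h(z)=\frac{1-|z|^2}{1+|z|^2},\qquad H=\sum_ih(z_i),
\]
so that \(\E H=0\).  By \eqref{eq:round},
\[
 z\cdot\nabla Q=q_N(1-h),\qquad z\cdot\nabla h=-(1-h^2),\qquad
 \frac{|\nabla h|^2}{\Delta Q}=\frac{1-h^2}{q_N}.
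\]
Integration by parts along the dilation field gives
\[
 \E\sum_iz_i\cdot\nabla_iH
 =\E\Bigl[H\Bigl(\sum_iz_i\cdot\nabla Q(z_i)-2N-\Gamma\tbinom N2\Bigr)\Bigr]
 =-q_N\,\E H^2 .
\]
Thus \(\E H^2=\cD_0(H)^2=\cE_{\rho_*}(H)/(\beta+8\pi)\).

The inequality in (ii) is Proposition~\ref{prop:radial} with \(W=0\) and
\(\Delta Q=\beta/\pi\).  The center of mass is Gaussian, and
\(F=\re\sum_iz_i\) has variance \(2\pi N/\beta\).  This gives equality.
\end{proof}

\section{Application II: The bulk limit and its universality}\label{sec:limit}

We construct the limit on the round sphere by adding one particle at a time.
We then compare the other models with the round one.  In this section
\(\Gamma\) is fixed, \(N\) is large, and constants do not depend on \(N\).

In the variable \(y=\sqrt{(N-1)/\pi}\,z\), the potential \eqref{eq:round}
becomes
\[
 Q_N^*(y)=q_N\log\Bigl(1+\frac{\pi|y|^2}{N-1}\Bigr).
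\]
We write \(\E_N^*\) for expectation under \(\cP_{N,Q^*_N}\).  The one-point
density of this gas and the Laplacian of its potential are
\begin{equation}\label{eq:rounddensity}
 \frac N{N-1}\Bigl(1+\frac{\pi|y|^2}{N-1}\Bigr)^{-2},
 \qquad
 \Delta Q_N^*=\Bigl(2\pi\Gamma+\frac{8\pi}{N-1}\Bigr)
 \Bigl(1+\frac{\pi|y|^2}{N-1}\Bigr)^{-2}.
\end{equation}

\subsection{Change of potential}

Let \(Q_0,Q_1\) satisfy Assumption~\ref{ass}.  Then so does
\(Q_t=(1-t)Q_0+tQ_1\), by H\"older's inequality.  Write \(\E_t\) and
\(\Cov_t\) for the law \(\cP_{N,Q_t}\).  Let \(\psi\) be smooth, with
\(\re\psi=Q_1-Q_0\) and \(\im\psi\) bounded, and let \(G=\sum_i\psi(y_i)\).
For \(0<t<1\), \(\re G\) has exponential moments under \(\E_t\).  For every
bounded real \(F\), the map \(t\mapsto\E_tF\) is continuous on \([0,1]\), and
\begin{equation}\label{eq:derivative}
 \frac{\mathrm d}{\mathrm dt}\E_tF=-\re\Cov_t(F,G),\qquad0<t<1 .
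\end{equation}
Only \(\db\psi\) enters \eqref{eq:weighted}.  We can therefore choose
\(\im\psi\) so as to cancel the harmonic part of \(Q_1-Q_0\).

\begin{lemma}\label{lem:compare}
Let \(Q_0=Q_N^*\).  Suppose that either \(Q_1\) is neutral, or \(Q_1\) and
\(\psi\) are radial.  Let \(\Lambda\ge1\), \(R=\sqrt N/\Lambda\) and
\(0\le\varepsilon\le\Lambda N^{-1/2}\).  Assume that, for \(0<t<1\),
\begin{enumerate}
\item[(a)] \(\Delta Q_t\ge1/\Lambda\) and
\(|\db\psi(y)|\le\varepsilon(1+|y|)^3\) on \(B_R\);
\item[(b)] \(\displaystyle\E_t\sum_i\mathbf1_{|y_i|\ge R}
\frac{|\db\psi(y_i)|^2}{\Delta Q_t(y_i)}\le\Lambda N^\Lambda t^{-3/2}\).
\end{enumerate}
Then every local observable with \(A_F\subset B_R\) satisfies
\[
 |\E_1F-\E_0F|\le C_{F,\Lambda}\bigl(\varepsilon+e^{-c_\Lambda\sqrt N}\bigr).
\]
\end{lemma}

\begin{proof}
Let \(a=1/(4\sqrt\Lambda)\) and \(\omega(y)=a\min\{|y|,R\}\).  Both \(\omega\)
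and \(2\omega\) are admissible in Theorem~\ref{thm:weighted} with
\(\theta=1/2\).  We first bound the weighted number of particles
\[
 n(t)=\E_tH,\qquad H=\sum_ie^{-2\omega(y_i)} .
\]
By \eqref{eq:rounddensity}, \(n(0)\le C\).  We have
\(\cD_\omega(H)^2\le n(t)\).  Moreover, (a) and (b) give
\[
 \cD_{-\omega}(G)^2\le C\varepsilon^2N+CN^\Lambda e^{-2aR}t^{-3/2}
 \le Ct^{-3/2}.
\]
Hence \(|n'(t)|\le Ct^{-3/4}\sqrt{n(t)}\) by \eqref{eq:derivative} and
\eqref{eq:weighted}.  It follows that \(n(t)\le C\) on \([0,1]\).

We now use the weight \(2\omega\).  Since
\(|\nabla_iF|\le L_F\mathbf1_{A_F}(y_i)\), we have
\(\cD_{2\omega}(F)^2\le C_Fn(t)\).  Since
\((1+|y|)^6e^{-4\omega}\le Ce^{-2\omega}\) on \(B_R\), we have
\[
 \cD_{-2\omega}(G)^2\le C\varepsilon^2n(t)+CN^\Lambda e^{-4aR}t^{-3/2}.
\]
For fixed \(N\) the function \(F\) is bounded.  We insert these two estimates
in \eqref{eq:weighted} and integrate \eqref{eq:derivative} over \(t\).
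\end{proof}

The next lemma controls the particles far from the origin.

\begin{lemma}\label{lem:tail}
Let \(Q_0\) and \(\psi=Q_1-Q_0\) be radial, and let \(L>0\).  Suppose that
\[
 rQ_0'(r)\ge\Gamma(N-1)+4-\frac{L^2}{r^2}
 \quad\text{and}\quad\psi'(r)\ge0\qquad\text{for }r\ge L .
\]
Then the density \(p\) of \(|z_1|\) under \(\cP_{N,Q_t}\) satisfies
\[
 p(r)\le14L^2r^{-3}e^{-t(\psi(r)-\psi(2L))},\qquad r\ge2L .
\]
\end{lemma}

\begin{proof}
It is enough to prove the bound conditionally on \(z_2,\dots,z_N\).  Then
\(p(r)\) is proportional to \(r^{1+\Gamma(N-1)}m(1/r)e^{-Q_0(r)-t\psi(r)}\),
where \(m(s)\) is the mean of \(\prod_{j\ge2}|1-z_j\zeta|^\Gamma\) over the
circle \(|\zeta|=s\).  This product is subharmonic in \(\zeta\), so \(m\) is
nondecreasing.  By the hypothesis on \(Q_0\), the function
\[
 r^3p(r)\,e^{t\psi(r)}\,e^{L^2/(2r^2)}
\]
is therefore nonincreasing on \([L,\infty)\).  Compare its value at \(r\) with
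its value at a point \(s\in[L,2L]\) where \(p(s)\le1/L\), and use
\(8e^{1/2}\le14\).
\end{proof}

\subsection{The limit on the round sphere}

\begin{proposition}\label{prop:cauchy}
For every local observable, \(|\E^*_{N+1}F-\E_N^*F|\le C_FN^{-2}\).
\end{proposition}

\begin{proof}
Let \(\E'\) denote expectation under \(\cP_{N,Q^*_{N+1}}\), the gas of \(N\)
particles in the potential for \(N+1\).  We compare both sides with \(\E'F\).

\smallskip\noindent\emph{Step 1: Removing a particle.}
View the gas of \(N+1\) particles on \(\mathbb S^2\), with \(y=\infty\) at the
pole \(\mathbf n\).  Conditionally on \(X_{N+1}=\mathbf n\), the other
particles have density proportional to
\(\prod_{i<j\le N}|X_i-X_j|^\Gamma\prod_{i\le N}|X_i-\mathbf n|^\Gamma\).  In
the variable \(y\), this law is \(\cP_{N,Q^*_{N+1}}\).

For small \(\delta>0\), let
\(G=\sum_i(1-\dist(X_i,\mathbf n)/\delta)_+\).  Then
\(\E^*_{N+1}G\ge cN\delta^2\).  In the spherical metric,
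\(|\nabla_iG|\le1/\delta\) and \(|\nabla_iF|\le C_F\sqrt N\).  The two
observables are localized near opposite poles.  Theorem~\ref{thm:screening},
in which now \(D\ge c\sqrt N\), gives
\[
 \Bigl|\frac{\E^*_{N+1}[FG]}{\E^*_{N+1}G}-\E^*_{N+1}F\Bigr|
 \le C_F\,\delta^{-3}e^{-c_1\sqrt N}.
\]
The quotient on the left is an average of \(\E^*_{N+1}[F\mid X_{N+1}=X]\) over
points \(X\) within distance \(\delta\) of \(\mathbf n\).  By rotation
invariance, this conditional expectation equals \(\E'[F\circ\mathcal R]\) for a
rotation \(\mathcal R\) of angle at most \(\delta\).  Furthermore,
\(|F\circ\mathcal R-F|\le C_FN^{3/2}\delta\).  Choosing
\(\delta=e^{-c_1\sqrt N/4}\), we find
\[
 |\E^*_{N+1}F-\E'F|\le C_Fe^{-c\sqrt N}.
\]

\smallskip\noindent\emph{Step 2: Adjusting the potential.}
We apply Lemma~\ref{lem:compare} with \(Q_1=Q^*_{N+1}\) and
\(\psi=Q^*_{N+1}-Q^*_N\).  With \(n=N-1\), we have
\(r(Q_N^*)'(r)=(\Gamma n+4)\pi r^2/(n+\pi r^2)\).  Differentiating in \(n\)
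gives
\[
 r\psi'(r)=\int_{N-1}^N
 \frac{\pi r^2(\Gamma\pi r^2-4)}{(n+\pi r^2)^2}\dd n .
\]
Hence \(|\psi'(r)|\le CN^{-2}(1+r)^3\).  Together with
\eqref{eq:rounddensity}, this gives (a) with \(\varepsilon=CN^{-2}\).

For \(r\ge1\) we have \(|\psi'(r)|\le C/r\), and so
\(|\psi'|^2/\Delta Q_t\le Cr^2\).  Take \(L=CN\) with \(C\) large.  Then the
hypotheses of Lemma~\ref{lem:tail} hold, and \(r\psi'(r)\ge\Gamma/2\) for
\(r\ge L\).  Therefore
\[
 \E_t|y_1|^2\le4L^2+14L^2\int_{2L}^\infty\Bigl(\frac r{2L}\Bigr)^{-t\Gamma/2}
 \frac{\dd r}r\le\frac{CN^2}t .
\]
This proves (b), and hence \(|\E'F-\E_N^*F|\le C_FN^{-2}\).
\end{proof}

By \eqref{eq:rounddensity}, the point processes \(\cP_{N,Q_N^*}\) are tight.
By Proposition~\ref{prop:cauchy}, their Laplace functionals converge for all
nonnegative test functions in \(C_c^\infty\).  They therefore converge in law,
and we define \(\cC_\Gamma\) to be the limit.

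Theorem~\ref{thm:gap}(i), applied to linear statistics, bounds the second
moment of the number of points in any bounded set, uniformly in \(N\).  A local
observable is continuous for the vague topology and is bounded by a constant
times one plus such a number.  By uniform integrability and
Proposition~\ref{prop:cauchy},
\begin{equation}\label{eq:roundlimit}
 |\E_N^*F-\E_{\cC_\Gamma}F|\le C_FN^{-1}.
\end{equation}
In particular, \(\cC_\Gamma\) has intensity one.

Each \(\cP_{N,Q_N^*}\) is invariant under rotations about the origin and under
complex conjugation.  For \(b\in\C\), it is also invariant under
\[
 y\longmapsto\frac{y+b}{1-\pi\bar b\,y/(N-1)},
\]
which is a rotation of the sphere.  As \(N\to\infty\), this map and its inverse
converge locally uniformly to the translations by \(b\) and \(-b\).  Hence
\(\cC_\Gamma\) is invariant under all isometries.

\subsection{The quadratic gas}

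\begin{proposition}\label{prop:quadratic}
Let \(0<r_1<r_0<1\), and let \(\rho\) be a radial background equal to
\(1/\pi\) on \(B_{r_0}\).  Let \(F\) be a real observable with
\(|\nabla_iF|\le\mathbf1_{B_{r_1}}(z_i)\).  Then the expectations of \(F\) for
the quadratic gas and for \(\cP^\beta_{N,\rho}\) differ by at most
\(Ce^{-c\sqrt N}\).
\end{proposition}

\begin{proof}
We work in the variable \(z\).  Let \(Q_0=Q_\rho\),
\(Q_1=\frac\beta{4\pi}|z|^2\), \(\psi=Q_1-Q_0\) and \(G=\sum_i\psi(z_i)\).  On
\(B_{r_0}\), both potentials are radial with Laplacian \(\beta/\pi\).  Hence
\(\psi\) is constant there.  On all of \(\C\) we have
\(\Delta Q_t\ge t\beta/\pi\) and \(|\nabla\psi|\le C\beta(1+|z|)\).

By \eqref{eq:curvature} and the neutrality of \(Q_0\),
\[
 rQ_0'(r)=\Gamma(N-1)+4-\frac1{2\pi}\int_{|z|>r}\Delta Q_0
 \ge\Gamma(N-1)+4-\frac{CN}{r^2}.
\]
Lemma~\ref{lem:tail} thus applies with \(L=C\sqrt N\), and \(\psi'(r)\ge r\)
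for \(r\ge L\).  It gives \(\E_t|z_1|^2\le CN(1+\log(1/t))\).  Consequently
\(\cD_0(G)^2\le CN^3t^{-3/2}\), while \(\cD_0(F)^2\le C\).

Now apply Theorem~\ref{thm:weighted} with \(\theta=1/2\) and
\[
 \omega(z)=\tfrac12\sqrt{\beta/\pi}\,\min\{(|z|-r_1)_+,\,r_0-r_1\}.
\]
Since \(F\) is localized in \(B_{r_1}\) and \(G\) outside \(B_{r_0}\), we get
\(|\Cov_t(F,G)|\le Ct^{-3/4}e^{-c\sqrt N}\).  Integrate
\eqref{eq:derivative}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

\begin{proof}[Proof of (i) and (ii)]
Let \(\ell^2=\pi\rho(x_0)\) and \(\rho'(z)=\ell^2\rho_*(\ell(z-x_0))\).  Then
\(\rho'\) is a background and \(\rho'(x_0)=\rho(x_0)\).  In the variable \(y\)
of the statement, \(Q_{\rho'}\) equals \(Q_N^*\) up to a constant.  We have
\[
 Q_\rho-Q_{\rho'}=\beta u+v,\qquad u=g*(\rho'-\rho),\qquad v=\log(\rho'/\rho).
\]
The functions \(u\) and \(v\) are smooth on the sphere and independent of
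\(N\).  Since \(\Delta u(x_0)=0\), the Taylor polynomial of \(u\) of degree two
at \(x_0\) is the real part of a holomorphic polynomial \(P\).  Let
\(\chi\in C_c^\infty(\C)\) be real and equal to one for \(|z-x_0|\le1\), and
set
\[
 \psi=\beta(u+\mathrm i\chi\im P)+v .
\]
For \(|z-x_0|\le1\) we have \(\psi=\beta(u-\re P)+\beta P+v\).  Therefore
\[
 |\db_z\psi|\le C(\beta|z-x_0|^2+1),
 \qquad\text{that is,}\qquad
 |\db_y\psi|\le CN^{-1/2}(1+|y|)^2 .
\]
On all of \(\C\) we have \(|\db_z\psi|^2\le C\beta^2\rho_*\), and
\(\Delta_zQ_t\ge c\beta\rho_*\) by \eqref{eq:curvature}.  Thus (a) and (b) of
Lemma~\ref{lem:compare} hold for the neutral potential \(Q_1=Q_\rho\), with
\(\varepsilon=CN^{-1/2}\).  All constants are locally uniform in \(x_0\).
Combining the lemma with \eqref{eq:roundlimit} proves (i).

For (ii), choose \(|x_0|<r_1<r_0<1\) and a background \(\rho\) as in
Proposition~\ref{prop:quadratic}.  Such a background exists because
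\(r_0^2<1\).  As a function of the \(z_i\), a local observable satisfies
\(|\nabla_iF|\le C_F\sqrt N\,\mathbf1_{B_{r_1}}(z_i)\) for large \(N\).  So
(ii) follows from (i) and Proposition~\ref{prop:quadratic}.
\end{proof}

\begin{proof}[Proof of (iii) and (iv)]
Apply Theorem~\ref{thm:screening} to the round gas.  By
\eqref{eq:rounddensity}, the quantity \(D\) converges to
\(\sqrt{2\pi\Gamma}\,\dist(A_F,A_G)\), and
\[
 \limsup_{N\to\infty}\frac{\cE_{\rho_*}(F)}\lambda
 =\limsup_{N\to\infty}\E_N^*\sum_i\frac{|\nabla_iF|^2}{\Delta Q_N^*(y_i)}
 \le\frac{L_F^2|A_F|}{2\pi\Gamma}.
\]
This proves (iii) for bounded \(F\) and \(G\).  Truncating an observable does
not increase its Lipschitz constant, and local observables belong to
\(L^2(\cC_\Gamma)\).  The general case follows.

In the same way, Theorem~\ref{thm:gap}(i) and the lower semicontinuity of the
variance give
\begin{equation}\label{eq:linear}
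 \Var_{\cC_\Gamma}\Bigl(\sum_y\varphi(y)\Bigr)
 \le\frac1{2\pi\Gamma}\int|\nabla\varphi|^2,\qquad\varphi\in C_c^\infty(\C).
\end{equation}
By stationarity, the left-hand side equals
\(\int|\widehat\varphi|^2\dd\mathsf S\) for a positive tempered measure
\(\mathsf S\), the spectral measure of the process.  Thus \eqref{eq:linear}
implies \(\mathsf S(\mathrm dk)\le C|k|^2\dd k\).  Next, replace \(\varphi(y)\)
by \(\varphi(y)e^{\mathrm ik_0\cdot y}\) and bound the variance by
\(\E(\sum_y|\varphi(y)|)^2\).  This shows that the \(\mathsf S\)-measure of
unit disks is uniformly bounded.

The Fourier transform of \(\mathbf1_{B_R}\) has square at most \(CR|k|^{-3}\).
By mollification and Fatou's lemma, the variance of the number of points in
\(B_R\) is therefore at most
\[
 CR\int_{|k|\le1}\frac{\dd k}{|k|}
 +CR\int_{|k|>1}\frac{\mathsf S(\mathrm dk)}{|k|^3}\le C_\Gamma R .\qedhere
\]
\end{proof}

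\section{Application III: Uniqueness of the free energy minimizer}
\label{sec:unique}

We first state the result of Lebl\'e and Serfaty \cite{LS} for the planar
logarithmic gas.  For a stationary point process \(P\) and \(m>0\), let
\[
 \cF_\Gamma^m(P)=\tfrac\Gamma2\,\mathbb W(P,m)+\mathrm{ent}(P).
\]
Here \(\mathbb W(P,m)\) is the renormalized energy in a background of density
\(m\), and \(\mathrm{ent}(P)\) is the specific entropy relative to the Poisson
process of intensity one.  Let \(V\) satisfy the growth and regularity
assumptions of \cite{LS}; the potential \(V=|z|^2\) does.  The tagged empirical
field is the random probability measure
\begin{equation}\label{eq:emp}
 \mathrm{Emp}_N=\frac1{|\Sigma|}\int_\Sigma
 \delta_{(x,\,\{\sqrt N(z_i-x)\}_{i\le N})}\dd x .
\end{equation}
We use the following two facts from \cite{LS}.

\begin{enumerate}
\item[(LS1)] Under \(\cP_{N,\Gamma NV/2}\), the field \(\mathrm{Emp}_N\)
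satisfies a large deviation principle at speed \(N\) for the weak topology,
with a good rate function.  For a tagged process with uniform first marginal
and stationary fibers \((P^x)_{x\in\Sigma}\), the rate is
\(\int_\Sigma\cF_\Gamma^{\mu_V(x)}(P^x)\dd x\) minus its minimum.  Otherwise
the rate is infinite.
\item[(LS2)] The minimizers of \(\cF_\Gamma^m\) for different values of \(m\)
are dilations of one another.
\end{enumerate}

The large deviation lower bound says that every minimizer appears with
probability \(e^{-o(N)}\).  We shall show that local averages concentrate at
speed \(N\), which leaves room for only one minimizer.

Take \(V=|z|^2\), so that \(\Sigma=B_1\) and \(\mu_V=1/\pi\).  In the variables
\(y_i=\sqrt Nz_i\), the potential is \(Q(y)=\frac\Gamma2|y|^2\).  Fix
\(0\le\varphi\in C_c^\infty(B_r)\) and a nonzero \(\chi\in C_c((0,1))\) with
\(0\le\chi\le1\).  For a configuration \(\mathcal Y\), define
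\[
 \Psi(x,\mathcal Y)
 =\chi(|x|)\exp\Bigl(-\sum_{y\in\mathcal Y}
 \varphi(e^{-\mathrm i\arg x}y)\Bigr),
 \qquad
 G=\pi N\int\Psi\dd\mathrm{Emp}_N .
\]
The function \(\Psi\) is bounded and continuous.  The factor
\(e^{-\mathrm i\arg x}\) makes \(G\) rotation invariant.

\begin{lemma}\label{lem:concentration}
For every \(\varepsilon>0\) there is \(c>0\) such that, for all \(N\ge2\), the
event \(|G-\E G|\ge\varepsilon N\) has probability at most \(2e^{-cN}\).
\end{lemma}

\begin{proof}
With \(\xi=\sqrt Nx\), we have
\[
 G=\int\chi\bigl(|\xi|/\sqrt N\bigr)F_\xi\dd\xi,\qquad
 F_\xi=\exp\Bigl(-\sum_i\varphi_\xi(y_i)\Bigr),
\]
where \(\varphi_\xi(y)=\varphi(e^{-\mathrm i\arg\xi}(y-\xi))\) is supported in
\(|y-\xi|\le r\).  Hence \(|\nabla_iG|\le C\).

Since \(\varphi\ge0\), we have
\(|\nabla\varphi|^2\le2\|\nabla^2\varphi\|_\infty\varphi\).  Using the
Cauchy--Schwarz inequality and \(se^{-s}\le1\), we obtain for
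\(v\in\mathbb R^{2N}\)
\[
 |\nabla^2F_\xi(v,v)|
 \le F_\xi\Bigl(\sum_i|\nabla\varphi_\xi(y_i)|^2+\|\nabla^2\varphi\|_\infty\Bigr)
 \sum_{|y_i-\xi|\le r}|v_i|^2
 \le C\sum_{|y_i-\xi|\le r}|v_i|^2 .
\]
Integration over \(\xi\) gives \(|\nabla^2G(v,v)|\le C|v|^2\), for every
configuration and every \(N\).

There is thus \(s_0>0\), independent of \(N\), such that
Proposition~\ref{prop:radial} applies with \(W=-sG\) and \(\tau=1/2\) whenever
\(|s|\le s_0\).  The second derivative of \(\log\E e^{sG}\) is the variance of
\(G\) under the tilted measure, so it is at most \(CN\).  It follows that
\[
 \log\E e^{s(G-\E G)}\le CNs^2,\qquad|s|\le s_0 .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let \(m=1/\pi\).  Write \(\mathcal L_P(\varphi)\) for the Laplace functional
\(\E_P\exp(-\sum_y\varphi(y))\), and let \(I=\int_{B_1}\chi(|x|)\dd x>0\).

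The gas with \(V=|z|^2\) is the quadratic gas dilated by \(\sqrt{(N-1)/N}\).
By Theorem~\ref{thm:limit}(ii), the configuration
\(\{\sqrt N(z_i-x)\}_{i\le N}\) converges in law to \(\cC_\Gamma^m\) for every
\(|x|<1\).  This limit is rotation invariant.  By bounded convergence,
\begin{equation}\label{eq:mean}
 \frac{\E G}N\longrightarrow I\,\mathcal L_{\cC^m_\Gamma}(\varphi).
\end{equation}

The rate function in (LS1) is good, so it has a zero.  Almost every fiber of a
zero minimizes \(\cF^m_\Gamma\).  Thus minimizers exist; let \(P\) be one of
them.

The law of the gas is rotation invariant.  The rate function is therefore
unchanged when the tag and the configuration are rotated together.  Applying
this to tagged processes with constant fiber shows that \(\cF_\Gamma^m\) is
rotation invariant.  Let \(\bar P\) be the tagged process whose fiber at \(x\)
is \(P\) rotated by the angle \(\arg x\).  Each fiber is a minimizer, so
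\(\bar P\) has rate zero.  Moreover,
\(\pi\int\Psi\dd\bar P=I\,\mathcal L_P(\varphi)\).

By the lower bound in (LS1), for every \(\varepsilon>0\) the event
\[
 \bigl|G/N-I\,\mathcal L_P(\varphi)\bigr|<\varepsilon
\]
has probability \(e^{-o(N)}\).  In view of Lemma~\ref{lem:concentration} and
\eqref{eq:mean}, this forces
\(\mathcal L_P(\varphi)=\mathcal L_{\cC_\Gamma^m}(\varphi)\).  Since
\(\varphi\) is arbitrary, \(P=\cC_\Gamma^m\).  By (LS2), the same holds for
every \(m>0\).

For a general potential \(V\), the rate function in (LS1) now vanishes only at
the tagged process with fibers \(\cC_\Gamma^{\mu_V(x)}\).  Since the rate
function is good, the large deviation upper bound shows that
\(\mathrm{Emp}_N\) converges to this process in probability.
\end{proof}

\end{document}
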